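\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage{times}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{defi}{Definition}[section]
\newtheorem{lem}[defi]{Lemma}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{theo}[defi]{Theorem}
\newtheorem{rk}[defi]{Remark}
\newtheorem{ex}[defi]{Example}
\numberwithin{equation}{section}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\ddc}{dd^c}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Proj}{\mathrm{P}}
\newcommand{\Exp}{\mathbf{E}}
\newcommand{\Ps}{\mathcal{P}}
\newcommand{\Xs}{\mathcal{X}}
\newcommand{\Us}{\mathcal{U}}
\newcommand{\Ene}{\mathcal{E}}
\newcommand{\Rate}{\mathcal{H}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Env}{\Pi}
\newcommand{\WP}{\omega_{\mathrm{WP}}}
\newcommand{\us}{u_\star}

\title[Random pluricanonical forms]{K\"ahler--Einstein and Weil--Petersson metrics from a random pluricanonical form}
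\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a projective manifold $X$ of general type, the area $\int_X|s|^{2/k}$ of pluricanonical forms determines a probability measure on the linear system $|kK_X|$, without any choice of metric. We prove that, when $k$ grows to infinity, the normalised volume form of a random $s$ converges to the K\"ahler--Einstein volume form. If $K_X$ is ample, it satisfies a large deviation principle, whose rate function is the relative entropy of the Monge--Amp\`ere measure of a weight with respect to its own volume form. As an application, the Segre forms of the area metric converge to the powers of the Weil--Petersson form, for smooth families of canonically polarised manifolds of any dimension. This is the higher-dimensional counterpart, away from singular fibres, of a conjecture made by Sauvaget for curves.
\end{abstract}

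\maketitle

\section{Introduction}

A pluricanonical form $s\in H^0(X,kK_X)$ on a projective manifold $X$ of dimension $n$ defines a volume form $|s|^{2/k}$. Its total mass, which we call the \emph{area} of $s$, is the pseudonorm of Narasimhan and Simha~\cite{NS68}. The logarithm of the area is plurisubharmonic in $s$, and its Monge--Amp\`ere measure is a probability measure on $|kK_X|$ which depends on nothing but $X$ and $k$. We address two questions on the limit $k\to+\infty$.
\begin{enumerate}[label=(\alph*),ref=\alph*]
\item\label{q:a} What does the volume form of a typical $s$ look like, and how unlikely are the other ones?
\item\label{q:b} When $X$ moves in a family, what is the limit of the Segre forms of the area metric?
\end{enumerate}

For curves, $|s|^{2/k}$ is a flat metric with conical singularities, and the top power of the curvature of the area metric is the Masur--Veech volume form, up to a constant~\cite{Sau20}. Sauvaget~\cite[Conjecture~1.2]{Sau24} conjectured that the answer to~\eqref{q:b} is given by the powers of the Weil--Petersson form, on the grounds that the zeros of $s$ should spread out and produce the hyperbolic metric. He pointed out that, without marked points and for compactly supported test forms, this follows from the work of Ma and Zhang~\cite{MZ23}. A proof of the conjecture, with cone points and up to the boundary of the moduli space, is given in the recent preprint~\cite{WP26}, which is the closest work to ours. For $n\geq2$, as far as we know, neither question has been answered, nor stated as a conjecture.

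Several ways of extracting a metric from pluricanonical forms are known. Maximising $|s|^{2/k}$ over forms with unit area leads to the supercanonical measure~\cite{BD12}, which is an envelope rather than the solution to an equation. The K\"ahler--Einstein metric is reached by Tsuji's iteration of Bergman kernels~\cite{Tsu10,SW10}, and by Berman's point processes~\cite{Ber17}, in which about $k^n$ interacting points are drawn on $X$. Gaussian random sections have also been much studied~\cite{SZ99,ZZ10}, but they only return the metric used to define them.

Our first result, Theorem~\ref{theo:conv}, states that one form drawn from the canonical measure is enough to recover the K\"ahler--Einstein metric, on every manifold of general type. The second one, Theorem~\ref{theo:LDP}, completes the answer to~\eqref{q:a} with a large deviation principle when $K_X$ is ample. We know of no earlier such principle, even for curves. The third one, Theorem~\ref{theo:WP}, answers~\eqref{q:b} for smooth families of canonically polarised manifolds.

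The difficulty in dimension $n\geq2$ is the following. On a curve, the K\"ahler--Einstein equation compares the area form with the distribution of zeros, and both pass to weak limits. In higher dimension, the Monge--Amp\`ere operator is not weakly continuous, and it vanishes on the weights $k^{-1}\log|s|^2$. The density of the canonical measure is a Gram determinant for a singular weight, which may blow up near singular divisors. We never estimate this determinant from above. We apply instead the comparison principle in the projective space $|kK_X|$ itself, whose dimension grows with $k$, and this turns out to give the exact exponential rate.

\subsection*{Outline of the article} Section~\ref{s:main} contains the definitions and the three theorems. The large deviation upper bound and Theorem~\ref{theo:conv} are proved in Section~\ref{s:ub}, and the lower bound in Section~\ref{s:lb}. Families are treated in Section~\ref{s:appl}, with the help of a second variation formula which is derived in Appendix~\ref{s:app}.

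\section{Notations and main results}\label{s:main}

\subsection{Spaces of weights} Let $X$ be a connected projective manifold of general type, with dimension $n\geq1$. We write $\ddc=\frac{i}{2\pi}\partial\bar\partial$, and $\Ent(\cdot|\cdot)$ for the relative entropy of probability measures.

A \emph{weight} $u$ is the data of a function in each holomorphic chart, such that the measure $e^u\,i^{n^2}\dd z\wedge\dd\bar z$ does not depend on the chart. This measure is denoted by $e^u$. The difference of two weights is a function on $X$. A weight is called continuous, smooth or plurisubharmonic (psh) if its local functions are.

Constants act on psh weights by addition. We denote by $\Ps$ the orbit space, and represent each orbit by the weight such that $\int_Xe^u=1$. With the $L^1$ topology, $\Ps$ is compact and metrisable. By Hartogs' Lemma, $u\mapsto\sup_X(u-v)$ is continuous on $\Ps$ for any continuous weight $v$, and $u\mapsto e^u$ is continuous for the total variation norm $\|\cdot\|$. We refer to~\cite{GZ17} for these facts.

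For a psh weight $u$, we let $\MA(u)$ be the non-pluripolar product $(\ddc u)^n$, divided by the volume of $K_X$. Its mass is at most $1$, and $u$ has \emph{full mass} if it is equal to $1$. By~\cite{BEGZ10}, there is a unique $\us\in\Ps$ such that
\begin{equation*}
\MA(\us)=e^{\us}.
\end{equation*}
If $K_X$ is ample, then $\us$ is smooth and $\ddc\us$ is the K\"ahler--Einstein metric of Aubin and Yau~\cite{Aub78,Yau78}.

\subsection{Area and canonical measure} Let $V_k:=H^0(X,kK_X)$. Its dimension $N=N_k$ is of order $k^n$. For $s\in V_k\setminus\{0\}$, $k^{-1}\log|s|^2$ is a psh weight, and we set
\begin{equation*}
A(s):=\int_X|s|^{2/k},\qquad \psi_k(s):=k\log A(s),\qquad u_s:=\frac1k\log|s|^2-\log A(s).
\end{equation*}
Thus $u_s\in\Ps$ only depends on the line $[s]\in\Proj(V_k)=|kK_X|$, and $\ddc u_s$ is $1/k$ times the current of integration on the divisor of $s$.

The function $\psi_k$ is continuous, and it is psh because an integral of log-psh functions is log-psh. It is also \emph{log-homogeneous}, in the sense that $\psi_k(\lambda s)=\psi_k(s)+\log|\lambda|^2$. Hence $\ddc\psi_k$ descends to a positive current on $\Proj(V_k)$, in the hyperplane class, with continuous local potentials. Its powers are defined in the sense of Bedford and Taylor~\cite{BT82}, and do not charge proper analytic subsets.

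\begin{defi}[Canonical measure]
We denote by $P_k:=(\ddc\psi_k)^{N-1}$ the resulting probability measure on $\Proj(V_k)$, and by $\PP_k$ the law of $u_s$ under $P_k$.
\end{defi}

\begin{ex}[Holomorphic $n$-forms]
If $k=1$ and $V_1\neq0$, the area is the Hodge norm squared, and $P_1$ is the associated Fubini--Study measure.
\end{ex}

\begin{ex}[Curves]
If $n=1$ and $k$ is large, then $P_k$-almost surely, $|s|^{2/k}$ is a flat metric with $k(2g-2)$ cone points of angle $2\pi(1+1/k)$, where $g$ is the genus of $X$.
\end{ex}

\subsection{Convergence and large deviations}

\begin{defi}[Rate function]
For $u\in\Ps$, we let $\Rate(u):=\Ent(\MA(u)|e^u)$ if $u$ has full mass, and $\Rate(u):=+\infty$ otherwise.
\end{defi}

This is the analogue, in negative curvature, of Hamilton's entropy of surfaces~\cite{Ham88} and of the $H$-functional of Fano manifolds~\cite{He16}. It vanishes only at $\us$.

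\begin{theo}[Convergence to the K\"ahler--Einstein metric]\label{theo:conv}
Let $X$ be of general type. For all closed sets $F\subset\Ps$,
\begin{equation*}
\limsup_{k\to+\infty}\frac1{N_k}\log\PP_k(F)\leq-\inf_F\Rate.
\end{equation*}
Moreover, for all $\epsilon>0$, there exists $c>0$ such that, for $k$ large enough,
\begin{equation*}
P_k\left(\left\|\frac{|s|^{2/k}}{A(s)}-e^{\us}\right\|\geq\epsilon\right)\leq e^{-cN_k}.
\end{equation*}
The normalised divisors $\ddc u_s$ converge weakly to $\ddc\us$, in probability.
\end{theo}

\begin{theo}[LDP for $\PP_k$]\label{theo:LDP}
If $K_X$ is ample, then the sequence $\PP_k$ satisfies a large deviation principle on $\Ps$, with speed $N_k$ and good rate function $\Rate$.
\end{theo}

\subsection{Families and the Weil--Petersson form}\label{ss:fam} Let $\pi:\Xs\to B$ be a proper holomorphic submersion between complex manifolds, whose fibres $X_t$ are connected and have an ample canonical bundle. Our statement is local on $B$. We therefore assume that $B$ is a small ball, and that $k\geq2$ is so large that $kK_{X_t}$ has no base point for any $t$. We identify the $(1,1)$-form $\frac i{2\pi}\sum h_{a\bar b}\,\dd t_a\wedge\dd\bar t_b$ with the Hermitian form $h$.

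The weights $\us$ of the fibres form a smooth weight on $K_{\Xs/B}$. Let $\omega:=\ddc\us$, seen as a form on $\Xs$. A vector $\xi\in T_tB$ has a unique lift $v_\xi$ which is $\omega$-orthogonal to $X_t$, and $\mu_\xi:=\bar\partial v_\xi|_{X_t}$ is the harmonic representative of its Kodaira--Spencer class. The \emph{Weil--Petersson form} is defined by the first identity below, and satisfies the second one~\cite{Sch12}:
\begin{equation}\label{eq:WP}
\WP(\xi):=\int_{X_t}|\mu_\xi|^2e^{\us},\qquad \WP=\frac{\pi_*(\omega^{n+1})}{(n+1)\,K_{X_t}^n}.
\end{equation}

The spaces $H^0(X_t,kK_{X_t})$ form a vector bundle $E_k$ with rank $N_k$. Let $p:\Proj(E_k)\to B$ be its bundle of lines, and let $\alpha_k:=\ddc\psi_k$, the derivatives now being taken in all directions. We shall see that $\psi_k$ becomes psh after the addition of a smooth function of $t$, so that the powers of $\alpha_k$ are well-defined. The currents $p_*(\alpha_k^{N_k-1+d})$ are the \emph{Segre forms} of the area metric.

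\begin{theo}[Limit of the Segre forms]\label{theo:WP}
For all $d\geq0$, the currents $(kN_k)^{-d}p_*(\alpha_k^{N_k-1+d})$ are forms whose coefficients are locally bounded, uniformly in $k$, and
\begin{equation*}
\lim_{k\to+\infty}\frac{1}{(-kN_k)^d}\,p_*\left(\alpha_k^{N_k-1+d}\right)=\frac{\WP^d}{d!}\qquad\text{in $L^1_{\mathrm{loc}}(B)$.}
\end{equation*}
\end{theo}

For curves, $N_k\sim k(2g-2)$, and we recover the scaling $(-k^2)^{-d}$ of~\cite{Sau24}.

\begin{rk}[What is not covered]
We do not prove the large deviation lower bound when $K_X$ is big but not ample. Unlike the conjecture for curves, Theorem~\ref{theo:WP} involves no boundary divisor on the fibres, and says nothing of the behaviour near singular fibres.
\end{rk}

\subsection{Sketch of the proofs}\label{ss:sketch} By H\"older's inequality, $\psi_k$ lies below many Hermitian norms, and it nearly touches one of them on the event that $u_s$ is close to a given weight. The comparison principle bounds the probability of this event by the volume of the part of a simplex cut out by a half-space. The latter is estimated through the relative spectrum of two Hermitian norms. Letting these norms approach each other produces the variational formula for the relative entropy.

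The lower bound is obtained by a change of measure. For a smooth function $f:X\to\R$, we define
\begin{equation*}
A^f(s):=\int_Xe^f|s|^{2/k},\qquad\psi^f_k:=k\log A^f,\qquad P^f_k:=(\ddc\psi^f_k)^{N-1},
\end{equation*}
and let $\PP^f_k$ be the law of $u_s$ under $P^f_k$. We also define $\Rate^f$ as $\Rate$, with $e^u$ replaced by $e^{u+f}/\int_Xe^{u+f}$. All the $P^f_k$ have mass $1$ for a cohomological reason, and this replaces the computation of a partition function.

In a family, the horizontal part of $-\alpha_k/k$ lies between $0$ and a form which tends to $\WP$ by Theorem~\ref{theo:conv}. Its mean also tends to $\WP$, which forces it to concentrate.

\section{Large deviation upper bound}\label{s:ub}

In this section, $X$ is of general type. We fix a smooth function $f$, and a smooth weight $u_0$ such that $\int_Xe^{u_0}=1$.

\subsection{Tools from pluripotential theory} For a continuous weight $v$, let $\Env v$ be the largest psh weight below $v$, and let
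\begin{equation*}
Q_v(s):=\int_X|s|^2e^{-kv}\,e^{u_0},
\end{equation*}
which is a positive Hermitian form on $V_k$. We use the following results.
\begin{enumerate}[label=(P\arabic*),ref=P\arabic*]
\item\label{P:env} The weight $\Env v$ has minimal singularities, hence full mass, and $\MA(\Env v)$ is carried by $\{\Env v=v\}$~\cite{BB10}.
\item\label{P:BB} The Monge--Amp\`ere energy $\Ene$, defined on psh weights with minimal singularities, satisfies $\Ene(w')-\Ene(w)\geq\int_X(w'-w)\MA(w')$. For continuous weights $v,v'$, by~\cite[Theorem~A]{BB10},
\begin{equation*}
\lim_{k\to+\infty}\frac1{kN}\log\frac{\det Q_v}{\det Q_{v'}}=\Ene(\Env v')-\Ene(\Env v).
\end{equation*}
\item\label{P:loc} For psh weights $w,w'$, the measures $\MA(w)$ and $\MA(\max(w,w'))$ coincide on $\{w>w'\}$. If both have full mass, the \emph{comparison principle} $\MA(w')(w<w')\leq\MA(w)(w<w')$ holds~\cite{BEGZ10}. It also holds for continuous psh metrics on $\mathcal O(1)$ over a projective space.
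\item\label{P:lsc} If $w_j\to w$ in capacity, then $\liminf\MA(w_j)(U)\geq\MA(w)(U)$ for all open sets $U$, so that $\MA(w_j)\to\MA(w)$ weakly if $w$ has full mass~\cite[Theorem~2.3]{DDL18}. A sequence of psh weights which decreases to a psh weight converges to it in capacity~\cite{GZ17}.
\end{enumerate}

\subsection{A comparison inequality in projective space} The next lemma is the main step of the article. The function $w$ in its proof is a rooftop envelope in the sense of Darvas and Rubinstein~\cite{DR16}.

\begin{lem}[Reduction to the simplex]\label{lem:simplex}
Let $\psi$ be a continuous, psh and log-homogeneous function on $\C^N\setminus\{0\}$. Let $a\in\R^N$, and set
\begin{equation*}
Q_0(s):=\sum_{i=1}^N|s_i|^2,\qquad Q_1(s):=\sum_{i=1}^Ne^{-a_i}|s_i|^2.
\end{equation*}
If $\psi\leq\log Q_1$, then for all $\theta\geq0$ such that $\min_i(1+\theta a_i)>0$,
\begin{equation*}
(\ddc\psi)^{N-1}\left(\psi>\log Q_0\right)\leq\prod_{i=1}^N\frac1{1+\theta a_i}.
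\end{equation*}
\end{lem}
\begin{proof}
For $x\in\R^N$ and $\tau\in[0,1]$, let $L(x,\tau):=\log\sum_ie^{x_i-\tau a_i}$. This function is jointly convex, so that $\ell(x):=\min_\tau L(x,\tau)$ is convex. As a consequence,
\begin{equation*}
w(s):=\min_{\tau\in[0,1]}\log\sum_{i=1}^Ne^{-\tau a_i}|s_i|^2
\end{equation*}
is continuous, log-homogeneous and psh. Since $w\leq\log Q_0$ and $\psi\leq\log Q_1$,
\begin{equation*}
\{\psi>\log Q_0\}\subset\{w<\psi\}\subset\{w<\log Q_1\}.
\end{equation*}
By the comparison principle, the quantity to be bounded is therefore at most $(\ddc w)^{N-1}(w<\log Q_1)$.

The function $w$ is invariant under the torus, and $(\ddc w)^{N-1}$ does not charge the coordinate hyperplanes. The mass of an invariant set is then the normalised volume of its image by the subdifferential of $\ell$, in the simplex $\{\lambda\in\R_+^N:\sum_i\lambda_i=1\}$; see for instance~\cite{CGSZ19}. Let $x$ be such that $\ell(x)<L(x,1)$, and let $\tau<1$ attain the minimum. The smooth function $L(\cdot,\tau)$ touches $\ell$ from above at $x$, so that the subdifferential of $\ell$ at $x$ reduces to $\lambda:=\nabla_xL(x,\tau)$. Besides,
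\begin{equation*}
0\leq\partial_\tau L(x,\tau)=-\sum_i\lambda_ia_i.
\end{equation*}
It remains to bound the normalised volume of $\{\sum_i\lambda_ia_i\leq0\}$. This is the probability that $\sum_ia_iY_i\leq0$, where $Y_1,\ldots,Y_N$ are independent standard exponential variables. It is at most $\Exp[\exp(-\theta\sum_ia_iY_i)]=\prod_i(1+\theta a_i)^{-1}$.
\end{proof}

\subsection{Relative spectra} Let $v$ be a continuous weight and $g$ be a continuous function. We denote by $e^{-kb_1},\ldots,e^{-kb_N}$ the eigenvalues of $Q_{v+g}$ with respect to $Q_v$. Notice that $\min g\leq b_i\leq\max g$.

\begin{lem}[Probability of lying below a weight]\label{lem:below}
Assume that $\int_Xe^{v+g+f}<1$, and let $\delta>0$ be such that $\min g>-\delta$. For $k$ large enough,
\begin{equation*}
P^f_k\left(\frac1k\log|s|^2-\log A^f(s)<v\text{ on $X$}\right)\leq\prod_{i=1}^N\frac1{1+b_i/\delta}.
\end{equation*}
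\end{lem}
\begin{proof}
Let $v':=v+g$. By H\"older's inequality for the measure $e^{v'+f}$,
\begin{equation*}
\psi^f_k(s)\leq\log Q_{v'}(s)+\sup_X(v'+f-u_0)+(k-1)\log\int_Xe^{v'+f},
\end{equation*}
so that $\psi^f_k\leq\log Q_{v'}$ for $k$ large enough. On the event of the statement, $|s|^2e^{-kv}<A^f(s)^k$ everywhere, whence $\log Q_v(s)<\psi^f_k(s)$. We conclude by applying Lemma~\ref{lem:simplex} in a basis which diagonalises both forms, with $a_i=kb_i$ and $\theta=1/(k\delta)$.
\end{proof}

Limits of relative spectra are described in~\cite{Bern18,DLR20}. We only need a one-sided estimate, which follows directly from~\eqref{P:BB}.

\begin{lem}[Tail of the spectrum]\label{lem:tail}
For all $c<c'$,
\begin{equation*}
\liminf_{k\to+\infty}\frac1N\#\{i:b_i>c\}\geq\MA\big(\Env(v+\min(g,c'))\big)\big(g\geq c'\big).
\end{equation*}
\end{lem}
\begin{proof}
The form $Q_{v+\min(g,c)}$ lies between $\frac12(Q_{v+g}+e^{-kc}Q_v)$ and $Q_{v+g}+e^{-kc}Q_v$. Therefore
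\begin{equation*}
\log\frac{\det Q_v}{\det Q_{v+\min(g,c)}}=k\sum_{i=1}^N\min(b_i,c)+O(N).
\end{equation*}
Let $w:=\Env(v+\min(g,c))$ and $w':=\Env(v+\min(g,c'))$. By~\eqref{P:BB},
\begin{equation*}
\lim_{k\to+\infty}\frac1N\sum_{i=1}^N\big(\min(b_i,c')-\min(b_i,c)\big)=\Ene(w')-\Ene(w)\geq\int_X(w'-w)\MA(w').
\end{equation*}
The sum on the left is at most $(c'-c)\#\{i:b_i>c\}$. By~\eqref{P:env}, $\MA(w')$-almost everywhere, $w'-w\geq\min(g,c')-\min(g,c)$. The latter function is nonnegative, and equal to $c'-c$ on $\{g\geq c'\}$.
\end{proof}

\subsection{The local upper bound}

\begin{prop}[Local upper bound]\label{prop:ub}
For all $u\in\Ps$, with $O$ ranging over the open neighbourhoods of $u$,
\begin{equation*}
I(u):=\sup_O\,\liminf_{k\to+\infty}-\frac1N\log\PP^f_k(O)\geq\Rate^f(u).
\end{equation*}
\end{prop}
\begin{proof}
In this proof, we represent orbits by the weights such that $\int_Xe^{u+f}=1$. The representative of $u_s$ is then $k^{-1}\log|s|^2-\log A^f(s)$. Since $u$ is upper semicontinuous, there are continuous weights $v_j>u$ which decrease to $u$. The envelopes $\Env v_j$ also decrease to $u$, and the orbits whose representative is $<v_j$ on $X$ form an open neighbourhood of $u$. We define $\delta_j>0$ by
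\begin{equation*}
\int_Xe^{v_j+f}=1+\delta_j^2,
\end{equation*}
so that $\delta_j\to0$.

\emph{Step~1: a general bound.} Let $-1<m<M$, and let $\gamma_j:X\to[m,M]$ be continuous functions such that
\begin{equation}\label{eq:neg}
\limsup_{j\to+\infty}\int_X\gamma_je^{v_j+f}<0.
\end{equation}
For $j$ large enough,
\begin{equation*}
\int_Xe^{v_j+\delta_j\gamma_j+f}=1+\delta_j\int_X\gamma_je^{v_j+f}+O(\delta_j^2)<1,
\end{equation*}
so that Lemma~\ref{lem:below} applies with $v=v_j$, $g=\delta_j\gamma_j$ and $\delta=\delta_j$. The numbers $b_i/\delta_j$ lie in $[m,M]$, and
\begin{equation*}
\frac1N\sum_{i=1}^N\log\left(1+\frac{b_i}{\delta_j}\right)=\log(1+m)+\int_m^M\frac{\#\{i:b_i>\delta_jc\}}N\frac{\dd c}{1+c}.
\end{equation*}
We let $k$, and then $j$, grow to infinity. By Fatou's Lemma and Lemma~\ref{lem:tail},
\begin{equation}\label{eq:gen}
I(u)\geq\log(1+m)+\int_m^MR(c)\frac{\dd c}{1+c},
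\end{equation}
where
\begin{equation*}
R(c):=\sup_{c'\in(c,M)}\liminf_{j\to+\infty}\MA(w_{j})(\gamma_j\geq c'),\qquad w_j:=\Env\big(v_j+\delta_j\min(\gamma_j,c')\big).
\end{equation*}
For each $c'$, the weight $w_j$ differs from $\Env v_j$ by $O(\delta_j)$ uniformly. Hence $w_j$ converges to $u$ in capacity.

\emph{Step~2: $u$ has full mass.} Let $h$ be a continuous function and $\epsilon\in(0,1)$. We take $\gamma_j=\gamma$, where
\begin{equation*}
1+\gamma:=\frac{(1-\epsilon)e^h}{\int_Xe^{h+u+f}}.
\end{equation*}
The limit in~\eqref{eq:neg} is $-\epsilon$. By~\eqref{P:lsc}, $R(c)\geq\MA(u)(\gamma>c)$, so that~\eqref{eq:gen} yields
\begin{equation*}
I(u)\geq\int_X\log(1+\gamma)\MA(u)=\log(1-\epsilon)+\int_Xh\,\MA(u)-\log\int_Xe^he^{u+f}.
\end{equation*}
By the Donsker--Varadhan formula~\cite[Lemma~6.2.13]{DZ10}, the supremum of the right-hand side over $\epsilon$ and $h$ is $\Rate^f(u)$.

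\emph{Step~3: $\MA(u)$ has mass $\tau<1$.} Let $m=-1/2$ and $M>0$. We choose $T$ such that $(M+1/2)\int_Xe^{u_0-T+1+f}\leq1/4$, and take
\begin{equation*}
\gamma_j:=-\frac12+\left(M+\frac12\right)\min\big(1,(u_0-T+1-v_j)_+\big).
\end{equation*}
Wherever $\gamma_j>-1/2$, we have $v_j<u_0-T+1$. Thus $\int_X\gamma_je^{v_j+f}\leq-1/4$, and~\eqref{eq:neg} holds. Besides, $\gamma_j=M$ outside $U_j:=\{v_j>u_0-T\}$. We claim that
\begin{equation}\label{eq:claim}
\limsup_{j\to+\infty}\MA(w_j)(U_j)\leq\tau.
\end{equation}
Since $w_j$ has full mass, this implies $R\geq1-\tau$, and then $I(u)\geq-\log2+(1-\tau)\log(2+2M)$ by~\eqref{eq:gen}. As $M$ is arbitrary, $I(u)=+\infty$.

To prove~\eqref{eq:claim}, let $\phi:=\Env u_0-T-2$, $w_j':=\max(w_j,\phi)$ and $u':=\max(u,\phi)$. By~\eqref{P:env}, for $j$ large enough, $w_j\geq v_j-1$ holds $\MA(w_j)$-almost everywhere. Hence $w_j>\phi$ almost everywhere on $U_j$, and by~\eqref{P:loc},
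\begin{equation*}
\MA(w_j)(U_j)\leq\MA(w_j')(F_l),\qquad F_l:=\{v_l\geq u_0-T\},\quad l\leq j.
\end{equation*}
The weight $u'$ has minimal singularities and $w'_j\to u'$ in capacity, so that $\MA(w'_j)\to\MA(u')$ weakly. As $F_l$ is closed, the left-hand side of~\eqref{eq:claim} is at most $\MA(u')(F_l)$ for all $l$. The sets $F_l$ decrease to $\{u\geq u_0-T\}\subset\{u>\phi\}$, where $\MA(u')=\MA(u)$. This gives~\eqref{eq:claim}.
\end{proof}

\begin{lem}[Concentration]\label{lem:conc}
Let $u\in\Ps$ be such that $\Rate^f(u)=0$. For all open neighbourhoods $O$ of $u$, there exists $c>0$ such that $\PP^f_k(\Ps\setminus O)\leq e^{-cN}$ for $k$ large enough.
\end{lem}
\begin{proof}
Let $u'$ be another zero of $\Rate^f$. After adding constants, both weights have full mass and solve $\MA(w)=e^{w+f}$. The comparison principle gives $\int_{u<u'}e^{u'+f}\leq\int_{u<u'}e^{u+f}$, so that $u\geq u'$ almost everywhere, and $u=u'$ by symmetry. By Proposition~\ref{prop:ub}, each point of the compact set $\Ps\setminus O$ thus has a neighbourhood with exponentially small probability. Finitely many of them cover this set.
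\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:conv}]
Take $f=0$. A closed subset of $\Ps$ is compact, so that the first statement follows from Proposition~\ref{prop:ub} by a finite covering. The other ones follow from Lemma~\ref{lem:conc} and the continuity of $u\mapsto e^u$ and $u\mapsto\ddc u$.
\end{proof}

\section{Proof of Theorem~\ref{theo:LDP}}\label{s:lb}

We now assume that $K_X$ is ample and that $kK_X$ has no base point. By Bertini's Theorem, the forms with a smooth reduced divisor make up a dense Zariski open set $\Us\subset\Proj(V_k)$, which carries all the measures $P^f_k$.

\subsection{Change of measure} For $[s]\in\Us$, we define a positive Hermitian form on $V_k$ by
\begin{equation*}
G^f_s(\sigma):=\int_X|\sigma|^2|s|^{2/k-2}e^f.
\end{equation*}
Near a zero, $s$ can be taken as a coordinate, holomorphically in the parameters. A partition of unity then shows that $G^f_s$ is finite, and that $A^f(s)$ and $G^f_s$ depend smoothly on $s$. The same holds jointly in $(t,s)$ when $X$ moves in a family.

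\begin{lem}[Densities]\label{lem:dens}
On $\Us$, the form $\ddc\psi^f_k$ is smooth and positive, and for all smooth functions $h$,
\begin{equation*}
\frac{\dd P^{f+h}_k}{\dd P^f_k}([s])=\frac{\det G^{f+h}_s}{\det G^f_s}\left(\frac{A^f(s)}{A^{f+h}(s)}\right)^N.
\end{equation*}
\end{lem}
\begin{proof}
At each point of $X$, in the sense of distributions in $\lambda\in\C$,
\begin{equation*}
\partial_\lambda\partial_{\bar\lambda}|s+\lambda\sigma|^{2/k}=k^{-2}|\sigma|^2|s+\lambda\sigma|^{2/k-2}.
\end{equation*}
Integrating over $X$, we find that the complex Hessian of $A^f$ at $s$ is $k^{-2}G^f_s$. Likewise, its derivative in the direction $\sigma$ is $k^{-1}G^f_s(\sigma,s)$, while $A^f(s)=G^f_s(s)$. The Hessian of $\psi^f_k$ is therefore
\begin{equation*}
\sigma\mapsto\frac1k\left(\frac{G^f_s(\sigma)}{G^f_s(s)}-\frac{|G^f_s(\sigma,s)|^2}{G^f_s(s)^2}\right),
\end{equation*}
which is $1/k$ times the Fubini--Study metric of $G^f_s$ at the point $[s]$. We conclude by recalling that the Fubini--Study volume of a Hermitian form $G$ at $[s]$ is proportional to $\det G/G(s)^N$.
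\end{proof}

For $u\in\Ps$, let $\nu^f_u:=e^{u+f}/\int_Xe^{u+f}$, and
\begin{equation*}
\Phi^f(u):=\Ent(\nu^f_u|e^u)=\int_Xf\,\dd\nu^f_u-\log\int_Xe^{u+f}.
\end{equation*}
The function $\Phi^f$ is continuous on $\Ps$.

\begin{lem}[Entropy cost]\label{lem:cost}
We have $\Ent(P^f_k|P_k)\leq N\int_\Ps\Phi^f\,\dd\PP^f_k$.
\end{lem}
\begin{proof}
Let $\sigma_1,\ldots,\sigma_N$ be an orthonormal basis for $G^f_s$. The probability measure
\begin{equation*}
\beta_s:=\frac1N\sum_{i=1}^N|\sigma_i|^2|s|^{2/k-2}e^f
\end{equation*}
does not depend on the choice of this basis. We choose it orthogonal for $G^{f+h}_s$, and apply Jensen's inequality to each $G^{f+h}_s(\sigma_i)$. By Lemma~\ref{lem:dens}, we get
\begin{equation}\label{eq:jensen}
\frac1N\log\frac{\dd P^{f+h}_k}{\dd P^f_k}([s])\geq\int_Xh\,\dd\beta_s-\log\int_Xe^h\,\dd\nu^f_{u_s}.
\end{equation}
Let $\Exp$ denote the expectation under $P^f_k$. Since $P^{f+h}_k$ has mass $1$, the left-hand side has a nonpositive expectation. Taking $h=\epsilon f$, dividing by $\epsilon$ and letting $\epsilon\downarrow0$, we deduce that
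\begin{equation*}
\Exp\left[\int_Xf\,\dd\beta_s\right]\leq\Exp\left[\int_Xf\,\dd\nu^f_{u_s}\right].
\end{equation*}
On the other hand, \eqref{eq:jensen} with $h=-f$ reads
\begin{equation*}
\frac1N\log\frac{\dd P^f_k}{\dd P_k}([s])\leq\int_Xf\,\dd\beta_s-\log\int_Xe^{u_s+f}.
\end{equation*}
It remains to take the expectation.
\end{proof}

\subsection{The local lower bound}

\begin{prop}[Local lower bound]\label{prop:lb}
For all $u\in\Ps$ and all open neighbourhoods $O$ of $u$,
\begin{equation*}
\liminf_{k\to+\infty}\frac1N\log\PP_k(O)\geq-\Rate(u).
\end{equation*}
\end{prop}
\begin{proof}
We first assume that $u$ is smooth and strictly psh, and define $f$ by $\MA(u)=e^{u+f}$. Then $\Rate^f(u)=0$ and $\Phi^f(u)=\Rate(u)$. By Lemma~\ref{lem:conc}, $\PP^f_k$ converges to the Dirac mass at $u$, so that Lemma~\ref{lem:cost} gives $\limsup N^{-1}\Ent(P^f_k|P_k)\leq\Rate(u)$. Since $\PP^f_k(O)\to1$, the conclusion follows from the entropy inequality
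\begin{equation*}
\PP^f_k(O)\log\PP_k(O)\geq-\Ent(P^f_k|P_k)-\log2.
\end{equation*}

Let us now take any $u$ such that $\Rate(u)<+\infty$. We have
\begin{equation}\label{eq:split}
\Rate(u)=\Ent(\MA(u)|e^{\us})+\int_X(\us-u)\MA(u).
\end{equation}
Both terms are bounded from below, hence finite. In particular, $u$ has finite energy. By the approximation theorem of Berman, Darvas and Lu~\cite{BDL17}, there are smooth and strictly psh weights $u_j$ which converge to $u$ in the strong topology of finite energy weights, and such that $\Ent(\MA(u_j)|e^{\us})\to\Ent(\MA(u)|e^{\us})$. We may normalise them in $\Ps$. The last term in~\eqref{eq:split} is continuous for the strong topology~\cite{BBEGZ19}, so that $\Rate(u_j)\to\Rate(u)$. As $u_j\in O$ for $j$ large enough, the first case applies.
\end{proof}

Propositions~\ref{prop:ub} and~\ref{prop:lb} show that the lower and upper local rates of $\PP_k$ both coincide with $\Rate$. Since $\Ps$ is compact, Theorem~\ref{theo:LDP} follows from~\cite[Theorem~4.1.11]{DZ10}.

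\begin{rk}[Comparison with Berman's process]
The point processes of~\cite{Ber17} satisfy a large deviation principle with the same speed. Their rate function at the measure $\MA(u)$ is the Mabuchi functional, which by~\eqref{eq:split} is equal to $\Rate(u)+\Ene(u)-\Ene(\us)$. For $u\in\Ps$, concavity of $\Ene$ and Jensen's inequality give $\Ene(u)-\Ene(\us)\leq\int_X(u-\us)e^{\us}\leq0$. Thus the two models have the same limit, but an atypical metric is at least as costly for a random form as for random points.
\end{rk}

\section{Application to the Weil--Petersson form}\label{s:appl}

This section contains the proof of Theorem~\ref{theo:WP}, with the notations of Subsection~\ref{ss:fam}. We write $\Exp_t$ for the expectation under the canonical measure of $X_t$.

\subsection{The horizontal part of the curvature} We now denote by $\Us\subset\Proj(E_k)$ the set of forms with a smooth reduced divisor. Its complement is an analytic set which contains no fibre. On $\Us$, the form $\alpha_k$ is smooth, and positive along the fibres by Lemma~\ref{lem:dens}. It therefore splits as
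\begin{equation*}
\alpha_k=\alpha_k^{\mathrm{vert}}-kW_k,
\end{equation*}
where $\alpha^{\mathrm{vert}}_k\geq0$ has rank $N-1$ and the same restriction to the fibres as $\alpha_k$, while $W_k$ is, at each point $(t,[s])$, a Hermitian form on $T_tB$. The same splitting is used for curves in~\cite{WP26}. Explicitly,
\begin{equation}\label{eq:W}
-W_k(\xi)=\min\ \partial_\lambda\partial_{\bar\lambda}\log A(s(\lambda))\big|_{\lambda=0},
\end{equation}
where the minimum is taken over the holomorphic sections $s(\lambda)$ of $E_k$, above the line $t+\lambda\xi$, such that $s(0)=s$. We also introduce the Hermitian form
\begin{equation*}
\Gamma_k(\xi):=\int_{X_t}|\mu_\xi|^2e^{u_s},
\end{equation*}
which is continuous on $\Proj(E_k)$, and bounded locally in $t$, uniformly in $k$ and $s$.

\begin{lem}[Bounds on $W_k$]\label{lem:W}
We have $\alpha_k\geq-k\Gamma_k$ on $\Proj(E_k)$, and $0\leq W_k\leq\Gamma_k$ on $\Us$.
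\end{lem}
\begin{proof}
Let $(t(\lambda),s(\lambda))$ be a holomorphic disc in $E_k$ which avoids the zero section, and let us pull the family back to this disc. Let $\phi_0$ be a smooth psh weight on $K_{\Xs/B}$, for instance the Fubini--Study weight of a frame of $E_k$. We apply Lemma~\ref{lem:second} to the smooth psh weight
\begin{equation*}
\phi_\epsilon:=\frac1k\log\left(|s(\lambda)|^2+\epsilon e^{k\phi_0}\right),
\end{equation*}
with the lift given by $v_{t'(\lambda)}$. When $\epsilon$ vanishes, $e^{\phi_\epsilon}$ converges uniformly to $|s(\lambda)|^{2/k}$. Hence $\partial_\lambda\partial_{\bar\lambda}\log A(s(\lambda))\geq-\Gamma_k(t'(\lambda))$ in the sense of distributions. This proves that $\alpha_k\geq-k\Gamma_k$, and that $W_k\leq\Gamma_k$.

Let now $s(\lambda)$ attain the minimum in~\eqref{eq:W}. For $\lambda$ small, we endow $E_k$ with the smooth Hermitian metric
\begin{equation*}
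G_\lambda(\sigma):=\int_{X_{t+\lambda\xi}}|\sigma|^2|s(\lambda)|^{2/k-2}.
\end{equation*}
This is the $L^2$ metric on the direct image of $K_{\Xs/B}+(k-1)K_{\Xs/B}$, for the psh weight $(1-1/k)\log|s(\lambda)|^2$, whose multiplier ideal is trivial. It has semipositive curvature, by the theorem of Berndtsson, P\u aun and Takayama~\cite{BP08,PT18}. Choose a holomorphic section $\sigma(\lambda)$ such that $\sigma(0)=s$, and whose covariant derivative vanishes at $0$. Then $\partial_\lambda\partial_{\bar\lambda}\log G_\lambda(\sigma(\lambda))\leq0$ at $0$. By H\"older's inequality,
\begin{equation*}
\log A(\sigma(\lambda))\leq\frac1k\log G_\lambda(\sigma(\lambda))+\left(1-\frac1k\right)\log A(s(\lambda)),
\end{equation*}
with equality at $0$. Comparing the Laplacians of both sides at $0$ and using~\eqref{eq:W}, we get $-W_k(\xi)\leq-(1-1/k)W_k(\xi)$, that is, $W_k(\xi)\geq0$.
\end{proof}

By the first assertion, $\psi_k+Ck|t|^2$ is psh for some $C$, locally on $B$. The powers of $\alpha_k$ are thus well-defined, and have no mass outside $\Us$. Expanding them on $\Us$ and integrating along the fibres, we obtain
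\begin{equation}\label{eq:segre}
p_*\left(\alpha_k^{N-1+d}\right)=\binom{N-1+d}{d}(-k)^d\,\Exp_t\left[W_k^d\right].
\end{equation}

\subsection{Mean of the horizontal part}

\begin{lem}[Convergence of the mean]\label{lem:mean}
The forms $\Exp_t[W_k]$ converge to $\WP$ in the sense of currents on $B$.
\end{lem}
\begin{proof}
We compare the area with the Hermitian metric $h_k(s):=\int_{X_t}|s|^2e^{-(k-1)\us}$ on $E_k$. Let $\chi_k:=\log h_k$ and $\eta_k:=\ddc\chi_k$. We have $p_*(\eta_k^N)=-c_1(E_k,h_k)$. By the curvature asymptotics of direct images~\cite{Bern09,MZ23},
\begin{equation*}
c_1(E_k,h_k)=\frac{k^{n+1}}{(n+1)!}\,\pi_*(\omega^{n+1})+o(k^{n+1})
\end{equation*}
locally uniformly. With~\eqref{eq:WP}, this shows that $c_1(E_k,h_k)/(kN)\to\WP$. On the other hand, $p_*(\alpha_k^N)-p_*(\eta_k^N)=N\ddc e_k$, where
\begin{equation*}
e_k(t):=\frac1N\sum_{j=0}^{N-1}\int_{p^{-1}(t)}(\psi_k-\chi_k)\,\alpha_k^j\wedge\eta_k^{N-1-j}.
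\end{equation*}
By~\eqref{eq:segre} with $d=1$,
\begin{equation*}
\Exp_t[W_k]=\frac{c_1(E_k,h_k)}{kN}-\ddc\left(\frac{e_k}k\right),
\end{equation*}
and it suffices to prove that $e_k/k\to0$ in $L^1_{\mathrm{loc}}(B)$.

We have $\chi_k-\psi_k=\log\int_{X_t}e^{k(u_s-\us)}e^{\us}$, so that, by Jensen's inequality,
\begin{equation*}
0\leq\chi_k-\psi_k\leq k\sup_{X_t}(u_s-\us).
\end{equation*}
An integration by parts in the fibre shows that the terms in the definition of $e_k$ are nonincreasing in $j$. Consequently,
\begin{equation*}
0\leq-\frac{e_k(t)}k\leq\frac1k\Exp_t[\chi_k-\psi_k]\leq\Exp_t\left[\sup_{X_t}(u_s-\us)\right].
\end{equation*}
The supremum is a continuous function of $u_s\in\Ps$ which vanishes at $\us$, so that the right-hand side tends to $0$ for each $t$, by Lemma~\ref{lem:conc}. It is also locally bounded, uniformly in $k$, by the submean inequality for the probability density $e^{u_s}$ in coordinate balls. We conclude by dominated convergence.
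\end{proof}

\subsection{Proof of Theorem~\ref{theo:WP}} By Theorem~\ref{theo:conv} and dominated convergence, $\Exp_t[|\Gamma_k-\WP|]$ tends to $0$ in $L^1_{\mathrm{loc}}(B)$. By Lemma~\ref{lem:mean}, $\Exp_t[\Gamma_k-W_k]$ then tends to $0$ in the sense of currents. Since $\Gamma_k-W_k\geq0$, its norm is controlled by its trace, and therefore $\Exp_t[|\Gamma_k-W_k|]\to0$ in $L^1_{\mathrm{loc}}(B)$. We deduce that
\begin{equation*}
\lim_{k\to+\infty}\Exp_t\big[|W_k-\WP|\big]=0\qquad\text{in $L^1_{\mathrm{loc}}(B)$.}
\end{equation*}
By Lemma~\ref{lem:W}, $W_k$ is locally bounded, uniformly in $k$ and $s$. So is $\Exp_t[W_k^d]$, which converges to $\WP^d$ in $L^1_{\mathrm{loc}}(B)$. As $\binom{N-1+d}{d}\sim N^d/d!$, the theorem follows from~\eqref{eq:segre}. \qed

\appendix
\section{Second variation of the area}\label{s:app}

The following computation is of a classical type, see~\cite{Sch12}. We include it because we need it for a lift which is not adapted to the weight.

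Let $\Xs$ be a smooth family of compact complex manifolds $X_t$ over a disc, and let $v$ be a smooth vector field of type $(1,0)$ which lifts $\partial_t$. In local coordinates, $v=\partial_t+v^i\partial_i$, and we set $\mu^i_{\bar j}:=\partial_{\bar j}v^i$. The norm $|\mu|$ is computed with any Hermitian metric on the fibres.

\begin{lem}[Lower bound on the second variation]\label{lem:second}
Let $\phi$ be a smooth psh weight on $K_{\Xs/B}$, and $a(t):=\int_{X_t}e^\phi$. Then
\begin{equation*}
\partial_t\partial_{\bar t}\log a\geq-\frac1a\int_{X_t}|\mu|^2e^\phi.
\end{equation*}
\end{lem}
\begin{proof}
The function $D:=v(\phi)+\partial_iv^i$ is globally defined, since it is the divergence of $v$ for the measure $e^\phi\,i\,\dd t\wedge\dd\bar t$. For all smooth functions $F$ on $\Xs$,
\begin{equation*}
\partial_t\int_{X_t}Fe^\phi=\int_{X_t}\big(v(F)+DF\big)e^\phi.
\end{equation*}
Indeed, if $F$ is supported in a chart, the two sides differ by the integral of $\partial_i(v^iFe^\phi)$. Using this formula and its conjugate, we get
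\begin{equation*}
\partial_ta=\int_{X_t}De^\phi,\qquad\partial_{\bar t}\partial_ta=\int_{X_t}\big(\bar v(D)+|D|^2\big)e^\phi.
\end{equation*}
Let $\zeta^i:=\bar v(v^i)$ be the components of the vertical vector field $\bar\partial v(\bar v)$. Since $\bar v(\partial_iv^i)=\partial_i\zeta^i-\mu^i_{\bar j}\overline{\mu^j_{\bar i}}$,
\begin{equation*}
\bar v(D)=\partial\bar\partial\phi(v,\bar v)+e^{-\phi}\partial_i(\zeta^ie^\phi)-\mu^i_{\bar j}\overline{\mu^j_{\bar i}}.
\end{equation*}
The first term is nonnegative, the second one has a vanishing integral against $e^\phi$, and $\mu^i_{\bar j}\overline{\mu^j_{\bar i}}\leq|\mu|^2$. The Cauchy--Schwarz inequality $|\partial_ta|^2\leq a\int_{X_t}|D|^2e^\phi$ completes the proof.
\end{proof}

\end{document}
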